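\documentclass[11pt]{article}

\title{\sc\Large The complexity of orbit equivalence\\ for actions of non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Sym}{Sym}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\U{{\mathbb U}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}

\newcommand{\sformat}[1]{\addtocounter{section}{1}\bigskip
\begin{center}{\sc \Roman{section}. #1}\end{center}}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every countable non-amenable group, and in particular for $\F_n$, $2\leq n\leq\infty$, orbit equivalence of free ergodic measure preserving actions is Borel bireducible with the universal orbit equivalence relation of Polish group actions. The same holds for conjugacy, and mixing actions suffice. It follows that isomorphism of separable II$_1$ factors has this complexity as well.
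\end{abstract}

\sformat{Introduction}

Two measure preserving (m.p.) actions of countable groups on standard probability spaces are \emph{orbit equivalent} if some isomorphism of the spaces carries almost every orbit onto an orbit. They are \emph{stably orbit equivalent} if their orbit relations become isomorphic after restriction to suitable non-null sets with normalized measure. By the theorems of Dye \cite{dye} and Ornstein and Weiss \cite{ow}, all free ergodic actions of infinite amenable groups are orbit equivalent.

For non-amenable groups one asks how hard the classification is. For equivalence relations $E,F$ on standard Borel spaces, write $E\leq_B F$ if there is a Borel map $f$ with
$$
xEy\iff f(x)\,F\,f(y).
$$
Among the relations induced by Borel actions of Polish groups there is a $\leq_B$-largest one. A relation bireducible with it is called a \emph{complete orbit equivalence relation}. Examples are isometry of Polish metric spaces \cite{gk}, isomorphism of separable C$^*$-algebras \cite{sabok}, homeomorphism of compacta \cite{zie}, and topological conjugacy of minimal compact systems \cite{dai}.

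Gaboriau and Popa \cite{gp} found continuum many orbit inequivalent free ergodic actions of $\F_n$, $n\geq 2$. T\"ornquist \cite{to} showed that eventual equality $E_0$ on $2^\N$ reduces to orbit equivalence of free actions of $\F_n$, and suggested that the true complexity is much higher. Ioana \cite{io} and Epstein \cite{ep} extended the first result to all non-amenable groups, and Epstein, Ioana, Kechris and Tsankov (see \cite{ikt}) ruled out classification by countable structures. In this paper we determine the complexity exactly:

\paragraph{Theorem 1.} Let $\Gamma$ be a countable non-amenable group, and let $E$ be induced by a Borel action of a Polish group. There is a Borel map $x\mapsto\alpha_x$ into the free mixing m.p. actions of $\Gamma$ on a standard probability space such that
\begin{enumerate}[(i)]
\item if $xEy$, then $\alpha_x$ and $\alpha_y$ are conjugate;
\item if $\alpha_x$ and $\alpha_y$ are stably orbit equivalent, then $xEy$.
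\end{enumerate}
Hence orbit equivalence and conjugacy of free ergodic (or free mixing) actions of $\Gamma$ are complete orbit equivalence relations.

\bigskip

The strongest earlier result known to us builds on \cite{et}:

\paragraph{Theorem (Gardella--Lupini, \cite{galu}).} For every countable non-amenable group, conjugacy, orbit equivalence and von Neumann equivalence of free weakly mixing actions are not Borel.

\bigskip

For conjugacy and orbit equivalence, Theorem 1 contains this result and those above, since a complete orbit equivalence relation is neither Borel nor classifiable by countable structures. It is optimal in two respects. The group cannot be amenable, and the lower bound cannot be raised: conjugacy is induced by a Polish group action, and orbit equivalence reduces to one by a theorem of Sasyk and T\"ornquist \cite[Theorem 16]{st}.

\paragraph{Outline and organization.} In section II we show that every isometry of the Urysohn space lifts to an affine symmetry of a weighted Hamming space. We deduce that a form of isomorphism of countable structures ``up to a summable error'' is complete. The lifting is a back-and-forth argument of Fra\"iss\'e type. Gao and Pestov \cite{gape} used $\ell^1$-type covers for abelian groups, and the device of replacing a closed set by a dense sequence comes from Zielinski \cite{zie}.

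In section III we reduce this relation to conjugacy of actions of $\F_3$. In section IV we pass to actions of $H=SL_3(\Z)$, where a superrigidity theorem of Drimbe applies.

It remains to hide an action of $H$ inside an action of $\Gamma$ so that it can be recovered from the orbits alone. As in \cite{ep} and \cite{galu}, we co-induce from a subrelation supplied by the theorem of Gaboriau and Lyons \cite{gl}. The separability arguments of those papers give only countable-to-one maps on classes. To obtain a reduction, we first thin out the subrelation by a percolation which makes it almost malnormal (section VI). We then locate the hidden action using the Noise Lemma of section V. This lemma is a probabilistic form of Popa's spectral gap argument \cite{popa}, as used for solid ergodicity by Chifan and Ioana \cite{ci} and, for actions co-induced from subgroups, by Drimbe \cite{dr2}. The pieces are put together in section VII.

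\bigskip

We also obtain the following two corollaries.

\paragraph{Corollary 1.} Isomorphism of separable II$_1$ factors is a complete orbit equivalence relation. So is von Neumann equivalence of free ergodic actions of $\F_n$, $2\leq n\leq\infty$.

\paragraph{Corollary 2.} Every Polish group is a topological quotient of a closed subgroup of the unitary group $U(\ell^2)$.

\bigskip

Corollary 2 answers a question of Kechris, settled for abelian groups in \cite{gape}. By the Mackey--Hjorth extension theorem, it implies that $U(\ell^2)$ induces a complete orbit equivalence relation, as asked in \cite[Question 9.3]{sabok}. That some non-universal Polish group does so was shown in \cite{dlp}.

\sformat{The Lifting Lemma}

A \emph{weighted set} is a countable set $I$ in which each $i$ has a weight $\|i\|\in\{2^{-k}:k\geq2\}$, every such value occurring infinitely often. For $y\subseteq I$ let $\|y\|=\sum_{i\in y}\|i\|$. We write $+$ for symmetric difference and $|y|$ for cardinality.

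Fix a weighted set $I$, and let
$$
L=\{y\subseteq I:\|y\|<\infty\},
$$
with the metric $\|y+y'\|$. This is a complete metric space without isolated points, and the set $L_0$ of finite subsets of $I$ is dense in it.

Let $(\U,d)$ be the Urysohn space. A 1-Lipschitz map $f$ from a non-empty finite subset $M$ of a metric space into $\U$ extends to any further point $b$. Indeed, it suffices to realize the Kat\v etov function $x\mapsto\min_{a\in M}(d(x,f(a))+d(a,b))$ on $f(M)$.

\paragraph{The Lifting Lemma.} There is a 1-Lipschitz map $\pi:L\to\U$ with dense image such that for every $g\in\Iso(\U)$ there are $t\in L$ and a weight preserving permutation $\tau$ of $I$ with
$$
\pi(\tau y+t)=g\pi(y)\qquad(y\in L).
$$

\begin{proof}
Call a 1-Lipschitz map $\pi:L_0\to\U$ \emph{rich} if it has dense image and the following property.

\begin{quote}
Let $s,A\in L_0$, let $\alpha$ be a weight, and let $*$ be a new point carrying some weight. Let $f$ be a 1-Lipschitz map from the subsets of $A\cup\{*\}$ to $\U$, with $d(f(y),\pi(s+y))<\alpha$ for all $y\subseteq A$. Then for every $\varepsilon>0$ there are distinct $i,j\in I\setminus A$ with $\|i\|=\alpha$ and $\|j\|=\|*\|$ such that, identifying $*$ with $j$,
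$$
d(f(y),\pi(s+\{i\}+y))<\varepsilon\qquad(y\subseteq A\cup\{j\}).
$$
\end{quote}

({\it i}) {\it Rich maps exist.} We use the Baire category theorem in the Polish space of 1-Lipschitz maps $L_0\to\U$, with pointwise convergence. The generic map has dense image, because $L_0$ is unbounded. In the second condition we may restrict $f$ and $\varepsilon$ to countable dense sets. Each instance then defines the union of a closed set and an open set, so it is enough to show that this union is dense.

Suppose that $\pi_0$ satisfies the hypothesis of the instance, and let $B\supseteq A\cup s$ be finite. Choose distinct $i,j\notin B$ of the right weights. Put $\pi(z)=\pi_0(z)$ for $z\subseteq B$, and $\pi(s+\{i\}+y)=f(y)$ for $y\subseteq A\cup\{j\}$. With $y_0=y\cap A$ we have
$$
d(\pi_0(z),f(y))\leq\|z+s+y_0\|+\alpha+\|y+y_0\|=\|z+s+\{i\}+y\|.
$$
So $\pi$ is 1-Lipschitz, and it extends to $L_0$ one point at a time. This proves density.

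\medskip

({\it ii}) {\it Any two rich maps $\pi_0,\pi_1$ are equivalent.} For $n\geq2$ we construct $s_n,t_n\in L_0$ and increasing weight preserving bijections $\tau_n:A_n\to A'_n$ between finite subsets of $I$, such that
$$
d(\pi_0(s_n+y),\pi_1(t_n+\tau_ny))<2^{-n}\qquad(y\subseteq A_n).
$$
Start with $A_2=s_2=\emptyset$, using that $\pi_1$ has dense image.

For even $n$, let $j$ be the first element of $I\setminus A_n$. Extend $\tau_n$ by $j\mapsto *$, where $\|*\|=\|j\|$, and put $f(\tau_ny)=\pi_0(s_n+y)$. Apply richness of $\pi_1$ to $t_n$, $A_n'$ and $f$, with $\alpha=2^{-n}$ and $\varepsilon=2^{-n-1}$, obtaining $i',j'$. Let $\tau_{n+1}(j)=j'$, $t_{n+1}=t_n+\{i'\}$ and $s_{n+1}=s_n$. For odd $n$, exchange the roles of the two maps.

Then $\tau=\bigcup\tau_n$ is a permutation of $I$, and $s_n\to s$, $t_n\to t$ in $L$. Extending both maps to $L$ by continuity, we get $\pi_0(s+y)=\pi_1(t+\tau y)$ for all $y\in L$.

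\medskip

Finally, if $\pi$ is rich then so is $g\pi$. Apply ({\it ii}) to $\pi_0=g\pi$ and $\pi_1=\pi$.
\end{proof}

\begin{proof}[Proof of Corollary 2.]
The isometries $k$ of $L$ which preserve the pseudometric $d(\pi y,\pi y')$ form a closed subgroup of $\Iso(L)$. It maps continuously to $\Iso(\U)$, and the map is onto by the Lifting Lemma, hence open. The kernel $e^{-\|y+y'\|}$ is positive definite, so the associated representation embeds $\Iso(L)$ as a closed subgroup of $U(\ell^2)$. Every Polish group is a closed subgroup of $\Iso(\U)$ \cite{usp}, and we take its preimage.
\end{proof}

Let $D$ be a weighted set and $G\leq\Sym(D)$ a closed group of weight preserving permutations. For $r,r'\subseteq D$ write
$$
r\approx r'\iff(\exists g\in G)\ \|gr+r'\|<\infty .
$$

\paragraph{Proposition 1.} There are $D$ and $G$ such that every relation induced by a Borel action of a Polish group is Borel reducible to $\approx$.

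\begin{proof}
By Gao and Kechris \cite{gk}, it suffices to reduce the action of $\Iso(\U)$ on the closed subsets of $\U$. For closed $C\subseteq\U$ define on $L^2$ the continuous function
$$
h_C(y,y')=d(\pi y,\pi y')+\min(1,d(\pi y,C)).
$$
For $q\in\Q$, the open set $O_q(C)=\{h_C>q\}$ is non-empty. List the points of $O_q(C)\cap L_0^2$ as
$$
p_{q,n}(C)=(p^1_{q,n}(C),p^2_{q,n}(C)),\qquad n\in\N,
$$
following a fixed enumeration of $L_0^2$. The accumulation points of this sequence form the closure of $O_q(C)$.

Let $D=\Q\times\N\times\{1,2\}\times I\times\Z_2$, weighted by the $I$-coordinate, and let
$$
r_C=\{(q,n,e,i,\epsilon):\epsilon=1\text{ if and only if }i\in p^e_{q,n}(C)\}.
$$
The map $C\mapsto r_C$ is Borel. Let $G$ be the closed group of all permutations
$$
g(q,n,e,i,\epsilon)=(q,\sigma_qn,e,\tau i,\epsilon+\mathbf 1_t(\tau i)),
$$
where $\sigma_q\in\Sym(\N)$, $\tau$ preserves weights, and $t\subseteq I$ is arbitrary. Writing $ky=\tau y+t$, we have
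\begin{equation}\label{sum}
\|gr_C+r_{C'}\|=2\sum_{q,n,e}\|kp^e_{q,n}(C)+p^e_{q,\sigma_qn}(C')\|.
\end{equation}

Suppose that an isometry of $\U$ carries $C$ to $C'$, and let $k$ be its lift. Then $k\times k$ carries $O_q(C)$ onto $O_q(C')$. So the sequences $((k\times k)p_{q,n}(C))_n$ and $(p_{q,n}(C'))_n$ are dense in the same set, which has no isolated points. By back-and-forth we can match them with arbitrarily small total error. Hence (\ref{sum}) is finite for suitable $\sigma_q$.

Conversely, suppose that (\ref{sum}) is finite. Then $t\in L$, so $k$ is an isometry of $L$. Comparing accumulation points, we see that $k\times k$ carries $\overline{O_q(C)}$ onto $\overline{O_q(C')}$ for every $q$. Therefore $h_{C'}(ky,ky')=h_C(y,y')$. Taking first $y=y'$, we find that
$$
\min(1,d(\pi ky,C'))=\min(1,d(\pi y,C)),\qquad d(\pi ky,\pi ky')=d(\pi y,\pi y').
$$
Thus $\pi y\mapsto\pi ky$ extends to an isometry of $\U$ which carries $C$ onto $C'$.
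\end{proof}

\sformat{An action of $\F_3$}

From now on probability spaces are standard, and null sets are usually ignored.

\paragraph{Observation 1.} Suppose that an automorphism of $P^\N\times P'^\N$ commutes with the finite permutations of the $P$-coordinates and with those of the $P'$-coordinates. Then it has the form $\psi^\N\times\chi^\N$. Indeed, by the Hewitt--Savage law, the $\sigma$-algebra of one coordinate is the fixed algebra of the permutations which fix that coordinate. The same holds for a single power $P^\N$.

\paragraph{Proposition 2.} For any $D$ and $G$, the relation $\approx$ is Borel reducible to conjugacy of m.p. actions of $\F_3$ on a non-atomic probability space $\Omega$.

\begin{proof}
It is enough to reduce $\approx$ to simultaneous conjugacy of sequences $(T_n)_{n\in\Z}$ of automorphisms of a space $\Omega_0$. For we may let $\F_3$ act on $\Omega=\Omega_0^\Z$ by the shift, the transposition of the coordinates $0$ and $1$, and $\prod_nT_n$. By Observation 1, two such actions are conjugate exactly when the sequences are.

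\paragraph{A countable structure.} Let $D_k$ be the set of points of weight $2^{-k}$, let $B_k$ be the set of finite subsets of $D_k$, and let $S_0=D\sqcup\bigsqcup_kB_k$. Suppose that $g\in G$, and that $\Delta\subseteq D$ has each $\Delta_k=\Delta\cap D_k$ finite. Let $(g,\Delta)$ be the permutation of $S_0$ which is $g$ on $D$ and $x\mapsto gx+\Delta_k$ on $B_k$. These permutations form a closed group $\bar G$. For $r\subseteq D$ put
$$
E_r=\bigcup_k\{(x,i)\in B_k\times D_k:i\in x+r\}.
$$
Then $(g,\Delta)E_r=E_{r'}$ if and only if $gr+r'=\Delta$. Hence
\begin{equation}\label{approx}
r\approx r'\iff(g,\Delta)E_r=E_{r'}\text{ for some }(g,\Delta)\in\bar G\text{ with }\|\Delta\|<\infty.
\end{equation}

Let $S=\bigsqcup_{n\geq1}S_0^n$. Define $f_m:S\to S$ by $f_m(s_1,\ldots,s_n)=s_{\min(m,n)}$, and let $(R_m)$ list the $\bar G$-orbits in $S$. Since $\bar G$ is closed, the permutations of $S$ which commute with every $f_m$ and preserve every $R_m$ are exactly those induced by $\bar G$.

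\paragraph{The transformations.} Let $R$ be the compact ring $\Z_2^S$, with Haar measure. Let $Z_k$ be the space of functions $\varphi_k:B_k\to\Z_2$ of the form
$$
\varphi_k(x)=\varphi_k(\emptyset)+|x\cap e_k|\pmod 2,\qquad e_k\subseteq D_k.
$$
We give it the law in which $\varphi_k(\emptyset)$ is uniform and each point of $D_k$ belongs to $e_k$ with probability $2^{-k}$, all independently. Let $Z=(\prod_kZ_k)\times\Z_2$, with points $(\varphi,s)$. Let $\Phi(\varphi,s)\in R$ be equal to $\varphi_k$ on $B_k$ and to $0$ elsewhere.

Let $V_k$ be the m.p. involution of $Z\times Z$ which acts on $((\varphi,s),(\varphi',s'))$ by exchanging $\varphi_k$ and $\varphi'_k$ and adding $\varphi_k(\emptyset)+\varphi'_k(\emptyset)$ to both $s$ and $s'$.

On $\Omega_0=R^\N\times Z^\N$, with coordinates $c_n$ and $z_n$, the sequence associated to $r$ lists the following automorphisms, in an order independent of $r$:
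\begin{enumerate}[(a)]
\item the finite permutations of the $c_n$, and those of the $z_n$;
\item the maps which add to $c_0$ one of
$$
c_1,\quad c_1c_2,\quad c_1\circ f_m,\quad\mathbf 1_{R_m},\quad\mathbf 1_{E_r},\quad\Phi(z_0);
$$
\item the maps $V_k$, acting on $(z_0,z_1)$.
\end{enumerate}
This sequence depends continuously on $r$.

\paragraph{The conjugacies.} By (a), a conjugacy from the sequence of $r$ to that of $r'$ has the form $\psi^\N\times\chi^\N$. The first map in (b) forces $\psi$ to be additive a.e. Each coordinate of $\psi$ or $\psi^{-1}$ then agrees a.e. with a continuous character, so we may take $\psi$ to be a continuous group automorphism. The second map forces $\psi$ to be a ring automorphism. Hence $\psi(c)=c\circ\theta^{-1}$ for a permutation $\theta$ of $S$.

The remaining maps in (b) say exactly that $\theta=(g,\Delta)\in\bar G$, that $\theta E_r=E_{r'}$, and that
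$$
\chi(\varphi,s)=(\varphi\circ\theta^{-1},s+u(\varphi))
$$
for some Borel function $u$ into $\Z_2$. Every such $\chi$ preserves the measure. Put
$$
b_k(\varphi)=|g^{-1}\Delta_k\cap e_k|\bmod2,
$$
so that $\varphi_k(\theta^{-1}\emptyset)=\varphi_k(\emptyset)+b_k(\varphi)$. Write $\varphi^k$ for $\varphi$ with $\varphi_k$ replaced by $\varphi'_k$. Comparing the $s$-coordinates, we see that $\chi\times\chi$ commutes with $V_k$ if and only if
$$
u(\varphi^k)=u(\varphi)+b_k(\varphi)+b_k(\varphi')\quad\text{a.e.},
$$
that is, if and only if $u+b_k$ does not depend on $\varphi_k$. In view of (\ref{approx}), the following claim completes the proof.

\paragraph{Claim.} There is $u$ such that $u+b_k$ does not depend on $\varphi_k$, for every $k$, if and only if $\|\Delta\|<\infty$.

\medskip

If $\|\Delta\|=\sum_k2^{-k}|\Delta_k|$ is finite, then a.s. only finitely many $b_k$ are non-zero, and $u=\sum_kb_k$ works.

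Conversely, given $u$, the function $u+b_2+\cdots+b_n$ does not depend on $\varphi_2,\ldots,\varphi_n$. Let $a_n=\E(-1)^{u+b_2+\cdots+b_n}$. Then
$$
\E[(-1)^u\mid\varphi_2,\ldots,\varphi_n]=\pm a_n,
$$
so $|a_n|\to1$ by martingale convergence. By independence,
$$
a_{n-1}=a_n\,\E(-1)^{b_n}=a_n(1-2^{1-n})^{|\Delta_n|}.
$$
Hence $\prod_n(1-2^{1-n})^{|\Delta_n|}>0$, and so $\|\Delta\|<\infty$.
\end{proof}

\sformat{The group $SL_3(\Z)$}

Let $H=SL_3(\Z)$. Recall that ergodic actions on $Y$ and $Y'$ are stably orbit equivalent if and only if there are Borel maps $v:Y\to Y'$ and $v':Y'\to Y$ which pull back null sets to null sets, send orbits into orbits, and induce mutually inverse maps on orbits (see \cite{fu}). We use three known facts.

\begin{enumerate}[(a)]
\item (Drimbe, \cite[Theorem A]{dr}.) If an action of a property (T) group is co-induced from a subgroup of infinite index, then every cocycle into a countable group is cohomologous to a homomorphism.
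\item (Hua--Reiner, \cite{hr}.) Up to an inner automorphism, every automorphism of $H$ is the identity or $\iota(h)=(h^T)^{-1}$.
\item (A case of \cite[Theorem 2.24 and Proposition 4.33]{dgo}.) There is a subgroup $\Sigma\cong\F_4$ of $PGL_2(\Z)$ such that $\Sigma\cap g\Sigma g^{-1}$ is finite for all $g\notin\Sigma$.
\end{enumerate}

\paragraph{Proposition 3.} There is a Borel, conjugacy preserving map from the m.p. actions of $\F_3$ on $\Omega$ to the free ergodic m.p. actions of $H$ on a non-atomic space $(Y,\nu)$, such that two actions of $\F_3$ are conjugate whenever their images are stably orbit equivalent.

\begin{proof}
Let $P<H$ be the stabilizer of the line $\Q e_1$, and let $q:P\to PGL_2(\Z)$ be the surjection given by the action on $\Z^3/\Z e_1$. Fix a surjection $\Sigma\to\F_3$ that kills a generator. Its kernel $\Sigma_0$ is non-amenable. Put $\Lambda=q^{-1}(\Sigma)$ and $\Lambda_0=q^{-1}(\Sigma_0)$.

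An action of $\F_3=\Lambda/\Lambda_0$ on $\Omega$ is an action of $\Lambda$, and we co-induce it to an action of $H$ on $Y=\Omega^{H/\Lambda}$. This operation is Borel and preserves conjugacy. The action is weakly mixing because $\Lambda$ has infinite index. It is free because $\Omega$ is non-atomic and only the identity of $H$ fixes all rational lines.

\paragraph{Claim.} The only finite orbit of $\Lambda_0$ on $H/\Lambda$ is $\{\Lambda\}$, and $\iota(\Lambda_0)$ has no finite orbit.

\medskip

Let $\Lambda_1$ have finite index in $\Lambda_0$. For some $m\geq1$ it contains the maps which fix $e_1$ and add arbitrary multiples of $me_1$ to $e_2$ and $e_3$. So every non-zero $\Lambda_1$-invariant subspace of $\Q^3$ contains $e_1$.

If $\Lambda_1$ fixes $h\Lambda$, then it fixes the line $\Q he_1$, so $h\in P$. Then the infinite group $q(\Lambda_1)$ lies in $\Sigma\cap q(h)\Sigma q(h)^{-1}$, and (c) gives $h\in\Lambda$. If $\iota(\Lambda_1)$ fixes a coset, then $\Lambda_1$ preserves a rational plane, which must contain $e_1$. Then $q(\Lambda_1)$ fixes a line and is solvable, a contradiction. This proves the claim.

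\medskip

In a co-induced action, the functions invariant under a subgroup depend only on the coordinates with finite orbit. So the fixed algebra of $\Lambda_0$ is $L^\infty(\Omega)$, sitting at the coordinate $\Lambda$, and $\iota(\Lambda_0)$ acts ergodically.

Now let $v,v'$ witness a stable orbit equivalence between two such actions $Y$ and $Y'$. Apply (a) to the cocycle $\kappa$ given by $v(hy)=\kappa(h,y)v(y)$. After changing $v$ within orbits, we may assume that $v(hy)=\delta(h)v(y)$ for a homomorphism $\delta:H\to H$. Do the same for $v'$, obtaining $\delta'$.

Write $v'v(y)=c(y)y$. Then $c(hy)=\delta'\delta(h)c(y)h^{-1}$, so the non-null set $\{(y_1,y_2):c(y_1)=c(y_2)\}$ is invariant. By weak mixing $c$ is constant, and $\delta'\delta$ is inner. The same applies to $vv'$. Hence $\delta$ is an automorphism and $v$ is a non-singular isomorphism, which preserves the measure by ergodicity.

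By (b), after composing $v$ with an element of $H$, we may assume that $\delta$ is the identity or $\iota$. The second case is impossible, since $\iota(\Lambda_0)$ is ergodic and $\Lambda_0$ is not. So $v$ is a conjugacy. Its restriction to the fixed algebras of $\Lambda_0$ conjugates the two actions of $\F_3$.
\end{proof}

\sformat{The Noise Lemma}

An equivalence relation is \emph{nowhere hyperfinite} if none of its restrictions to non-null sets is hyperfinite. The orbit relation of a free m.p. action of a non-amenable group is an example. We will detect hyperfiniteness as follows.

\paragraph{Observation 2.} Let $T$ be a subrelation, on a non-null set $W$, of the orbit relation of a free m.p. action of $\Gamma$. Suppose that there are probability measures $\eta_k^w$ on $\Gamma w$, Borel in $w\in W$, such that for each $\gamma\in\Gamma$
$$
\|\eta_k^{\gamma w}-\eta_k^w\|_1\to0\quad\text{in measure on }\{w:wT\gamma w\}.
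$$
Then $T$ is hyperfinite. In particular, this holds if there is a $T$-invariant Borel choice of a non-empty finite subset of $\Gamma w$.

To see this, enumerate $\Gamma$, and send $z\in\Gamma w$ to $\gamma z$ for the first $\gamma$ with $\gamma z\in[w]_T$. This map depends only on $[w]_T$. The images of the $\eta^w_k$ verify Reiter's condition for $T$, and the Connes--Feldman--Weiss theorem \cite{cfw} applies.

\bigskip

For the rest of this section, $B$ and $P$ are probability spaces and $X=B\times P^\N$, with product measure $\mu$. A countable group $G$ acts on $B$ and on $X$, preserving the measures, by
$$
g(b,y)=(gb,y'),\qquad y'_{\sigma(g,b)n}=h_n(g,b)\,y_n.
$$
Here $\sigma(g,b)\in\Sym(\N)$ and the automorphisms $h_n(g,b)$ of $P$ are Borel in $b$. Fix a non-null set $W\subseteq X$ and a Borel map $u$ from $W$ to a standard Borel space $V$.

For $w=(b,y)\in X$ and $Q\subseteq\N$, let $w^Q$ be the random point obtained by independently resampling the coordinates $y_n$, $n\in Q$. For $K\subseteq\N$ put
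$$
W_K=\{w\in W:\P\big(w^{\N\setminus K}\in W\text{ and }u(w^{\N\setminus K})=u(w)\big)>0\}.
$$
Membership in $W_K$ is a Borel condition on $(w,K)$.

\paragraph{Lemma 1.} Up to null sets, $W_K$ is the largest subset of $W$ that is covered by countably many sets on each of which $u$ agrees with a Borel function of $(b,y|K)$. Moreover, $W_K\cap W_{K'}=W_{K\cap K'}$.

\begin{proof}
On $W_K$, the value $u(w)$ is an atom of the conditional distribution of $u$ given $(b,y|K)$. These atoms can be listed by countably many Borel functions of $(b,y|K)$. Conversely, suppose that $u$ agrees with a function of $(b,y|K)$ on $W'\subseteq W$. For a.e. $w\in W'$ we have $\P(w^{\N\setminus K}\in W')>0$, so $w\in W_K$.

For the last statement, the inclusion $\supseteq$ is now clear. Suppose that $u=v(b,y|K)=v'(b,y|K')$ on some set. Given $(b,y|K\cap K')$, the random variables $v$ and $v'$ are independent, so a.s. they agree only at atoms of the conditional distribution of $v$. Listing these atoms gives the other inclusion.
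\end{proof}

\paragraph{The Noise Lemma.} Suppose that $W_K$ is null for every finite $K$. Then there are probability vectors $p_k(w)$ on $\N$, Borel in $w\in W$, such that $\|p_k(w)\|_\infty\to0$ in measure, and for each $g\in G$
$$
\|p_k(gw)-\sigma(g,b)p_k(w)\|_1\to0
$$
in measure on $W(g)=\{w\in W:gw\in W,\ u(gw)=u(w)\}$.

\begin{proof}
For an integer $n\geq2$, let $Q_n\subseteq\N$ be the random set which contains each point independently with probability $1/n$.

\medskip

({\it i}) {\it Almost surely $W_{\N\setminus Q_n}$ is null.} Suppose not. By Fubini's theorem and L\'evy's zero--one law, there are $m$, a set $Q^0\subseteq[0,m)$, and a non-null set of $w$ for which
$$
\P\big(w\in W_{\N\setminus Q_n}\bigm|Q_n\cap[0,m)=Q^0\big)>1-1/n.
$$
Colour the integers $\geq m$ independently and uniformly with $n$ colours. Let $Q^1,\ldots,Q^n$ be the unions of $Q^0$ with the colour classes. Each of them has the conditional law above. So each such $w$ lies in $\bigcap_{i=1}^nW_{\N\setminus Q^i}$ with positive probability, and for some colouring this intersection is non-null. By Lemma 1 it is contained in $W_{[0,m)}$, contrary to the hypothesis.

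\medskip

({\it ii}) {\it The construction.} Take a refining sequence of finite Borel partitions $\mathcal P_l$ of $V$ which separates points. Define $\xi_l:X\to\ell^2(\mathcal P_l)$ to be $0$ off $W$, and on $W$ to be the basis vector of the cell containing $u(w)$.

Given $w$ and $Q$, freeze $b$ and the coordinates outside $Q$ at their values in $w$. Then $\xi_l$ becomes an element of
$$
L^2(P^Q)\otimes\ell^2(\mathcal P_l)=\bigoplus_{J\subseteq Q\text{ finite}}L^2_0(P)^{\otimes J}\otimes\ell^2(\mathcal P_l),
$$
where $L^2_0(P)=1^\perp$. Let $m_l(w,Q,J)$ be the squared norm of its $J$-component. Thus $\sum_Jm_l(w,Q,J)=\P(w^Q\in W)$. Put
$$
p_{n,l}(w)=\E\sum_{J\neq\emptyset}m_l(w,Q_n,J)\,\frac{\mathbf 1_J}{|J|}.
$$

A random half of $Q_n$ is distributed as $Q_{2n}$, and it misses a given $J\subseteq Q_n$ with probability $2^{-|J|}$. Hence
$$
\int\E\sum_Jm_l(w,Q_n,J)2^{-|J|}\,d\mu=\int\E\langle\xi_l(w),\xi_l(w^{Q_{2n}})\rangle\,d\mu.
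$$
As $l\to\infty$, the right side tends to the probability that $w$ and $w^{Q_{2n}}$ lie in $W$ and have the same image under $u$. This is $0$ by ({\it i}). So the total mass carried by the sets $J$ of any bounded size tends to $0$. For fixed $n$ it follows that, as $l\to\infty$,
\begin{equation}\label{mass}
\int\|p_{n,l}\|_\infty\,d\mu\to0,\qquad\int_W\|p_{n,l}\|_1\,d\mu\to\int_W\P(w^{Q_n}\in W)\,d\mu .
\end{equation}

\medskip

({\it iii}) {\it Almost invariance.} Fix $g$ and write $\sigma=\sigma(g,b)$. The map $g$ permutes the coordinates and transforms each of them separately. So $m_l(gw,\sigma Q,\sigma J)$ is the squared norm of the $J$-component of $\xi_l\circ g$, frozen at $(w,Q)$. The functions $\xi_l$ and $\xi_l\circ g$ have pointwise norm at most $1$ and agree on $W(g)$. By the Cauchy--Schwarz inequality,
$$
\sum_J|m_l(gw,\sigma Q,\sigma J)-m_l(w,Q,J)|\leq4\,\P(w^Q\notin W(g))^{1/2}.
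$$
Since $\sigma Q_n$ has the same law as $Q_n$, we obtain
\begin{equation}\label{inv}
\int_{W(g)}\|p_{n,l}(gw)-\sigma p_{n,l}(w)\|_1\,d\mu\leq4\Big(\int_{W(g)}\P(w^{Q_n}\notin W(g))\,d\mu\Big)^{1/2}.
\end{equation}

For every Borel set $W'$, approximation by cylinder sets shows that $\int_{W'}\P(w^{Q_n}\notin W')\,d\mu\to0$ as $n\to\infty$. Therefore the right side of (\ref{inv}) tends to $0$, uniformly in $l$, and the second limit in (\ref{mass}) tends to $\mu(W)$. Let $l=l(n)$ grow fast enough. Since $\|p_{n,l}\|_1\leq1$, we get $\|p_{n,l(n)}\|_1\to1$ in measure on $W$. Normalizing these vectors gives the lemma.
\end{proof}

\sformat{Clusters}

Fix a countable non-amenable group $\Gamma$, and let $X_0=\{0,1\}^{\Gamma\times\N}$ be its Bernoulli shift, with the uniform product measure. It is isomorphic to $[0,1]^\Gamma$. We use the following results.

\begin{enumerate}[(a)]
\item (Gaboriau--Lyons, \cite{gl}.) There is a free m.p. action of $\F_2$ on $[0,1]^\Gamma$ whose orbits are contained in the $\Gamma$-orbits.
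\item (Chifan--Ioana, \cite[Theorem 1]{ci}.) A non-hyperfinite subrelation of the orbit relation of $[0,1]^\Gamma$ has a non-hyperfinite ergodic component of positive measure.
\item (Gaboriau, \cite{gab}.) Treeings realize the cost, and hyperfinite relations have cost at most $1$. An ergodic treeable non-hyperfinite relation has cost $c>1$. Its restriction to a set of measure $t$ is treeable, with normalized cost $1+(c-1)/t$.
\item (Hjorth, \cite{hj}.) An ergodic treeable relation of integer cost $n$ is induced by a free action of $\F_n$.
\end{enumerate}

\paragraph{Proposition 4.} There are a non-null set $A\subseteq X_0$, a free m.p. action of a countable group $F$ on $A$ with orbits contained in the $\Gamma$-orbits, and a surjection $\rho:F\to H$ whose kernel $N$ is non-amenable and ergodic on $A$, with the following properties. Call the $F$-orbits \emph{clusters}.
\begin{enumerate}[(i)]
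\item There is a Borel rule which assigns to each pair of distinct clusters in the same $\Gamma$-orbit a point of that orbit.
\item The probability that $x$ and $\gamma x$ lie in the same cluster tends to $0$ as $\gamma\to\infty$.
\item Almost every $\Gamma$-orbit contains infinitely many clusters.
\end{enumerate}

\begin{proof}
Write $X_0=X_1\times([0,1]^2)^\Gamma$, with $X_1=[0,1]^\Gamma$. Lift to $X_0$ the action of $\F_2=\langle a,b\rangle$ on $X_1$ given by (a). It divides each $\Gamma$-orbit into $4$-regular trees. Let $d$ be the graph distance, with value $\infty$ between different trees.

Each $x\in X_0$ carries two numbers in $[0,1]$, read at the identity coordinate of the second factor. Let $p=5/9$. Declare the edge $\{x,ax\}$ open if the first number is less than $p$, and the edge $\{x,bx\}$ open if the second is. Given the $X_1$-coordinate, this is Bernoulli percolation on the trees. Write $x\leftrightarrow z$ if $x$ and $z$ are joined by an open path. We have chosen $p$ so that
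$$
2p>1\quad\text{and}\quad3p^2<1.
$$

The open edges form a treeing of cost $2p>1$. By (b) and (c), the relation $\leftrightarrow$ has an ergodic component of positive measure, with normalized cost in $(1,2]$. Restrict it to a subset on which the normalized cost is $7$. By (d), the restriction is induced by a free action of $\F_7$.

Let $N_0$ be the kernel of the map $\F_7\to\F_6$ which kills a generator. It is non-amenable, so by (b) it has an ergodic component $A$ of positive measure. The group $\F_7$ permutes the components of $N_0$. So the stabilizer $F$ of $A$ has finite index, and its orbits on $A$ are the classes of $\leftrightarrow$ restricted to $A$. The group $F/N_0$ is free of rank at least $6$, and therefore maps onto $H$, which is generated by six elementary matrices. This gives $\rho$, with $N\supseteq N_0$.

\medskip

(i) Fix $\gamma\in\Gamma$, and condition on the $X_1$-coordinate of $x$. If $x\leftrightarrow fx$ and $\gamma x\leftrightarrow\gamma fx$, but $x\not\leftrightarrow\gamma x$, then the two geodesics involved are open and disjoint. Hence the expected number of $f\in\F_2$ for which this happens is at most
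\begin{align*}
\sum_fp^{d(x,fx)+d(\gamma x,\gamma fx)}&\leq\frac12\sum_fp^{2d(x,fx)}+\frac12\sum_fp^{2d(\gamma x,\gamma fx)}\\
&\leq\sum_fp^{2|f|}<\infty.
\end{align*}
Here we used that the points $\gamma fx$ are distinct, and that $3p^2<1$. So in almost every orbit, for all distinct clusters $C,C'$ and all $\gamma$, the set $\{z\in C:\gamma z\in C'\}$ is finite. Take the first $\gamma$ for which it is non-empty, and choose its least point in a Borel linear order.

(ii) The probability is at most $\int p^{d(x,\gamma x)}dx$, and $d(x,\gamma x)\to\infty$ for each $x$.

(iii) By ergodicity the number of clusters in an orbit is constant. It is not $1$, since then (ii) would contradict that $X_0$ is mixing. If it were finite and at least $2$, then (i) would select a non-empty finite subset of each orbit, contradicting Observation 2.
\end{proof}

\paragraph{The action.} Let $H$ act on the non-atomic space $(Y,\nu)$. We co-induce as in \cite{ep}. Choose Borel maps $z_n:X_0\to A$ such that $(z_n(x))_{n\in\N}$ contains exactly one point from each cluster in $\Gamma x$. For $\gamma\in\Gamma$, define $\sigma(\gamma,x)\in\Sym(\N)$ and $f_n(\gamma,x)\in F$ by
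$$
z_{\sigma(\gamma,x)n}(\gamma x)=f_n(\gamma,x)\,z_n(x).
$$
Then $\Gamma$ acts freely on $X=X_0\times Y^\N$, preserving the product measure, by
$$
\gamma(x,y)=(\gamma x,y'),\qquad y'_{\sigma(\gamma,x)n}=\rho(f_n(\gamma,x))\,y_n.
$$
This action depends in a Borel way on the action of $H$, and conjugate actions of $H$ give conjugate actions of $\Gamma$.

Throughout, $w=(x,y)$ denotes a point of $X$. The action of $F$ lifts to $\tilde A=A\times Y^\N$, and we call its orbits clusters too. A point $w\in\tilde A$ has a \emph{label} $\lambda(w)\in Y$, defined by $\lambda(w)=\rho(f)y_n$ when $x=fz_n(x)$. More generally, $\lambda(\gamma w)=\rho(f)y_n$ when $\gamma x=fz_n(x)$. Thus
$$
\lambda(fw)=\rho(f)\lambda(w)\qquad(f\in F),
$$
and, given $x$, the labels of points of $\Gamma w$ in distinct clusters are independent with law $\nu$.

\paragraph{Lemma 2.}
\begin{enumerate}[(i)]
\item The action of $\Gamma$ on $X$ is mixing.
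\item Every $N$-invariant Borel subset of $\tilde A$ is a.e. of the form $\lambda^{-1}(Y_1)$.
\item Let $v,v'$ be Borel maps from $Y$ to a standard Borel space. In almost every orbit, if $z,z'$ lie in distinct clusters and $v(\lambda z)=v'(\lambda z')$, then this value is an atom of $v_*\nu$.
\end{enumerate}

\begin{proof}
(i) It suffices to consider bounded functions $\phi,\phi'$ which depend only on $x$ and the labels in $Ew\cap\tilde A$, for a finite set $E\subseteq\Gamma$. By Proposition 4 (ii), outside a set of $x$ whose measure tends to $0$ as $\gamma\to\infty$, no cluster meets both $Ex$ and $E\gamma x$. For such $x$, the functions $\phi$ and $\phi'\circ\gamma$ are conditionally independent given $x$. Now use that $X_0$ is mixing.

(ii) Let $\phi\in L^2(\tilde A)$ be $N$-invariant. Freeze $x$ and $\lambda(w)$, and decompose $\phi$ as in the proof of the Noise Lemma. The components are indexed by finite sets $J$ of clusters other than that of $w$. Their squared norms form a summable family, which is $N$-invariant because $N$ preserves $\lambda$.

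Suppose that on a non-null set some component with $J\neq\emptyset$ is non-zero. Take the union of the finitely many non-empty $J$ whose component has the largest norm. Pair each cluster in this union with the cluster of $w$. Proposition 4 (i) then gives an $N$-invariant non-empty finite subset of $\Gamma w$, contradicting Observation 2. So $\phi$ is a function of $(x,\lambda(w))$. As $N$ is ergodic on $A$, it is a function of $\lambda(w)$.

(iii) This follows from the conditional independence of $\lambda z$ and $\lambda z'$.
\end{proof}

\sformat{The main argument}

We now show that the labels can be recognized from the orbit relation of $X$.

\paragraph{Main Lemma.} Let $T$ be a nowhere hyperfinite subrelation, on a non-null set $W\subseteq X$, of the orbit relation of $\Gamma$. Let $u$ be a $T$-invariant Borel map from $W$ to a standard Borel space $V$. Then there is a countable set $\mathcal V$ of Borel maps $Y\to V$ such that for a.e. $w\in W$,
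$$
u(w)=v(\lambda z)\quad\text{for some }v\in\mathcal V\text{ and }z\in\Gamma w\cap\tilde A.
$$

\begin{proof}
The hypothesis passes to non-null subsets of $W$. By exhaustion, it is therefore enough to obtain the conclusion on some non-null subset.

\medskip

({\it i}) {\it Finitely many clusters.} Use the notation of section V with $B=X_0$, $P=Y$ and $G=\Gamma$. Suppose that $W_K$ is null for all finite $K$. We regard the vectors $p_k(w)$ of the Noise Lemma as probability measures on the set of clusters in $\Gamma w$. They are asymptotically $T$-invariant, and $p_k(w)\otimes p_k(w)$ gives the diagonal mass at most $\|p_k(w)\|_\infty$. Push the off-diagonal part forward by the rule of Proposition 4 (i), and put the remaining mass at $w$. By Observation 2, $T$ is hyperfinite, a contradiction.

So the union of the sets $W_K$, $K$ finite, is non-null. By Lemma 1, for a.e. $w$ in this union there is a least finite set $K(w)$ with $w\in W_{K(w)}$.

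\medskip

({\it ii}) {\it At most one cluster.} Suppose that $wT\gamma w$, so that $u(w)=u(\gamma w)$. A function of $(\gamma x,y'|K)$, where $\gamma w=(\gamma x,y')$, is a function of $(x,y|\sigma(\gamma,x)^{-1}K)$. By Lemma 1 and symmetry, the union above is $T$-invariant and $K(\gamma w)=\sigma(\gamma,x)K(w)$. In other words, the set of clusters indexed by $K(w)$ is $T$-invariant.

Where this set has at least two elements, Proposition 4 (i) gives a $T$-invariant non-empty finite subset of $\Gamma w$. By Observation 2 this happens only on a null set. So $|K(w)|\leq1$ a.e.

\medskip

({\it iii}) {\it Removing the dependence on $x$.} Suppose first that $|K(w)|=1$ on a non-null set. Shrinking $W$, we may assume that $K(w)=\{n\}$, that $u$ is a function of $(x,y_n)$, and that $z_n(x)=\gamma x$, for fixed $n$ and $\gamma$. Translate $W$, $T$ and $u$ by $\gamma$. We then have $W\subseteq\tilde A$, the $T$-invariant cluster of ({\it ii}) is the cluster of $w$ itself, and
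$$
u=v\circ j,\qquad\text{where }j(w)=(\lambda(w),x)\in Y\times X_0
$$
and $v$ is Borel. In particular, $T$ is contained in the orbit relation of $F$.

Let $W'\subseteq Y\times X_0$ be the set over which $W$ has positive conditional measure. Apply section V to $v$ on $W'$ and the product action of $G=\Gamma\times H$ on $Y\times X_0$. Here $B=Y$, $P=\{0,1\}$, and the coordinates are indexed by $\Gamma\times\N$, with $\Gamma$ acting by left translation.

If the hypothesis of the Noise Lemma holds, let $\bar p_k$ be the marginal of $p_k$ on $\Gamma$. Let $\eta_k^w$ be the image of $\bar p_k(j(w))$ under $\delta\mapsto\delta^{-1}w$. Whenever $wT\gamma w$, we have $\gamma w=fw$ for some $f\in F$, and hence
$$
j(\gamma w)=(\gamma,\rho(f))\,j(w),\qquad v(j(\gamma w))=v(j(w)).
$$
So the $\eta^w_k$ satisfy the condition of Observation 2, a contradiction.

Therefore $v$ agrees, on a non-null subset of $W'$, with a function of the label and finitely many bits of $x$. Fixing those bits, we get a non-null subset of $W'$ on which $v$ is a function of the label alone. Its preimage in $W$ is non-null, as required.

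In the remaining case $K(w)=\emptyset$, so $u$ is a function of $x$ on a non-null set. The same argument, with $G=\Gamma$, $B$ a point and $j(w)=x$, shows that $u$ is constant on a non-null set.
\end{proof}

\paragraph{Proposition 5.} Let $Y,Y'$ be ergodic actions of $H$ on non-atomic spaces, and let $X,X'$ be the associated actions of $\Gamma$. If $X$ and $X'$ are stably orbit equivalent, then so are $Y$ and $Y'$.

\begin{proof}
Let $\theta$ be an isomorphism between non-null restrictions of the orbit relations of $X$ and $X'$. By ergodicity it matches the orbits of $X$ with those of $X'$, preserving null sets of orbits. All statements below hold for almost every pair of matched orbits.

The set $\tilde A'$ is covered by countably many sets on which a map $w'\mapsto\theta^{-1}(\gamma w')$ is defined. Such a map carries the orbit relation of $N$ to a nowhere hyperfinite relation in $X$, and carries $\lambda'$ to a function invariant under that relation. By the Main Lemma, there is a countable set $\mathcal V$ of Borel maps $Y\to Y'$ such that for each $w'\in\tilde A'$,
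\begin{equation}\label{label}
\lambda'(w')=v(\lambda z)\quad\text{for some }v\in\mathcal V\text{ and some }z\in\tilde A\text{ in the matched orbit.}
\end{equation}
We may assume that $\mathcal V$ is closed under composition with elements of $H$ on both sides.

The measures $v_*\nu$, $v\in\mathcal V$, have only countably many atoms in all, while $\lambda'(w')$ has a non-atomic distribution. So by Lemma 2 (iii), the cluster of $z$ in (\ref{label}) is uniquely determined by $w'$. Since $\mathcal V$ is closed under $H$, this cluster depends only on the cluster $C'$ of $w'$, and $z$ may be taken to be any of its points. We denote it by $\Psi(C')$.

Symmetrically, we obtain a set $\mathcal V'$ and a map $\Psi'$ from the clusters of $X$ to those of $X'$. If $z\in C$, then $\lambda z=v'v(\lambda z_1)$ for some $v\in\mathcal V$, $v'\in\mathcal V'$ and $z_1\in\Psi\Psi'(C)$. As $\nu$ is non-atomic, Lemma 2 (iii) gives $\Psi\Psi'(C)=C$. Likewise $\Psi'\Psi(C')=C'$.

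For $z\in\tilde A$, let $C_z$ be its cluster. The set of labels $\lambda'(\Psi'C_z)$ is a single $H$-orbit. By (\ref{label}) it equals $Hv(\lambda z)$ for some $v\in\mathcal V$. For each $v$, the set of $z$ for which this equality holds is $N$-invariant, so by Lemma 2 (ii) it has the form $\lambda^{-1}(Y_v)$. The sets $Y_v$ cover $Y$. Piecing the maps together, we get one Borel map $v:Y\to Y'$ with
$$
\lambda'(\Psi'C_z)=Hv(\lambda z)\quad\text{for a.e. }z\in\tilde A.
$$
Replacing $z$ by $fz$ shows that $v$ sends orbits into orbits. It pulls back null sets to null sets, since almost no orbit of $X'$ contains a point whose label lies in a given null set.

Define $v':Y'\to Y$ in the same way. Since $\Psi$ and $\Psi'$ are mutually inverse, $v$ and $v'$ induce mutually inverse maps on orbits.
\end{proof}

\begin{proof}[Proof of Theorem 1.]
Compose the maps of Propositions 1, 2 and 3 with the construction of section VI. This is a Borel map into the free actions of $\Gamma$, and they are mixing by Lemma 2 (i). Equivalent points are sent to conjugate actions.

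If $\alpha_x$ and $\alpha_y$ are stably orbit equivalent, then so are the corresponding actions of $H$, by Proposition 5. By Proposition 3 the actions of $\F_3$ are conjugate, and Propositions 2 and 1 give $xEy$. The upper bounds were recalled in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary 1.]
By Popa and Vaes \cite{pv}, the factor $L^\infty(X)\rtimes\F_n$ of a free ergodic action has a unique Cartan subalgebra up to unitary conjugacy. By Singer's theorem \cite{si}, two such factors are therefore isomorphic exactly when the actions are orbit equivalent. The passage from an action to its factor is Borel, and isomorphism of separable factors reduces to a Polish group action \cite{st}. Now apply Theorem 1.
\end{proof}

\paragraph{Remark.} The last argument shows that von Neumann equivalence is complete for every non-amenable group all of whose free ergodic actions give factors with a unique Cartan subalgebra. We have not proved this for an arbitrary non-amenable group. Nor does the argument settle Sabok's conjecture (see \cite{open}) that conjugacy of single measure preserving transformations is complete.

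\begin{small}
\begin{thebibliography}{99}

\bibitem{open} J. Buzzi et al., Open questions in descriptive set theory and dynamical systems, arXiv:2305.00248.

\bibitem{ci} I. Chifan, A. Ioana, Ergodic subequivalence relations induced by a Bernoulli action, {\it Geom. Funct. Anal.} 20 (2010).

\bibitem{cfw} A. Connes, J. Feldman, B. Weiss, An amenable equivalence relation is generated by a single transformation, {\it Ergodic Theory Dynam. Systems} 1 (1981).

\bibitem{dgo} F. Dahmani, V. Guirardel, D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, {\it Mem. Amer. Math. Soc.} 245 (2017).

\bibitem{dai} X. Dai, W. Deng, Y. Shi, T. Wu, Y. Yang, The Borel complexity of conjugacy for minimal compact systems, arXiv:2612.11836.

\bibitem{dlp} L. Ding, R. Li, B. Peng, Complete orbit equivalence relation and non-universal Polish groups, arXiv:2601.13030.

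\bibitem{dr} D. Drimbe, Cocycle superrigidity for coinduced actions, {\it Ergodic Theory Dynam. Systems} 38 (2018), arXiv:1512.00093.

\bibitem{dr2} D. Drimbe, Solid ergodicity and orbit equivalence rigidity for coinduced actions, arXiv:2003.03708.

\bibitem{dye} H. Dye, On groups of measure preserving transformations I, {\it Amer. J. Math.} 81 (1959).

\bibitem{ep} I. Epstein, Orbit inequivalent actions of non-amenable groups, arXiv:0707.4215.

\bibitem{et} I. Epstein, A. T\"ornquist, The Borel complexity of von Neumann equivalence, arXiv:1109.2351.

\bibitem{fu} A. Furman, Orbit equivalence rigidity, {\it Ann. of Math.} 150 (1999).

\bibitem{gab} D. Gaboriau, Co\^ut des relations d'\'equivalence et des groupes, {\it Invent. Math.} 139 (2000).

\bibitem{gl} D. Gaboriau, R. Lyons, A measurable-group-theoretic solution to von Neumann's problem, {\it Invent. Math.} 177 (2009).

\bibitem{gp} D. Gaboriau, S. Popa, An uncountable family of nonorbit equivalent actions of $\F_n$, {\it J. Amer. Math. Soc.} 18 (2005).

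\bibitem{gk} S. Gao, A. Kechris, On the classification of Polish metric spaces up to isometry, {\it Mem. Amer. Math. Soc.} 161 (2003).

\bibitem{gape} S. Gao, V. Pestov, On a universality property of some abelian Polish groups, {\it Fund. Math.} 179 (2003).

\bibitem{galu} E. Gardella, M. Lupini, The complexity of conjugacy, orbit equivalence, and von Neumann equivalence of actions of nonamenable groups, arXiv:1708.01327.

\bibitem{hj} G. Hjorth, A lemma for cost attained, {\it Ann. Pure Appl. Logic} 143 (2006).

\bibitem{hr} L. K. Hua, I. Reiner, Automorphisms of the unimodular group, {\it Trans. Amer. Math. Soc.} 71 (1951).

\bibitem{io} A. Ioana, Orbit inequivalent actions for groups containing a copy of $\F_2$, {\it Invent. Math.} 185 (2011).

\bibitem{ikt} A. Ioana, A. Kechris, T. Tsankov, Subequivalence relations and positive-definite functions, {\it Groups Geom. Dyn.} 3 (2009).

\bibitem{ow} D. Ornstein, B. Weiss, Ergodic theory of amenable group actions I, {\it Bull. Amer. Math. Soc.} 2 (1980).

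\bibitem{popa} S. Popa, On the superrigidity of malleable actions with spectral gap, {\it J. Amer. Math. Soc.} 21 (2008).

\bibitem{pv} S. Popa, S. Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups, {\it Acta Math.} 212 (2014).

\bibitem{sabok} M. Sabok, Completeness of the isomorphism problem for separable C$^*$-algebras, {\it Invent. Math.} 204 (2016).

\bibitem{st} R. Sasyk, A. T\"ornquist, The classification problem for von Neumann factors, {\it J. Funct. Anal.} 256 (2009), arXiv:0903.4484.

\bibitem{si} I. M. Singer, Automorphisms of finite factors, {\it Amer. J. Math.} 77 (1955).

\bibitem{to} A. T\"ornquist, Orbit equivalence and actions of $\F_n$, {\it J. Symbolic Logic} 71 (2006).

\bibitem{usp} V. Uspenskij, On the group of isometries of the Urysohn universal metric space, {\it Comment. Math. Univ. Carolin.} 31 (1990).

\bibitem{zie} J. Zielinski, The complexity of the homeomorphism relation between compact metric spaces, {\it Adv. Math.} 291 (2016).

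\end{thebibliography}
\end{small}

\end{document}
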